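# Bulk universality for arbitrary smooth random matrix ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a real symmetric, Hermitian or quaternion self-dual $N\times N$ random matrix with density $e^{-\mathcal W}$ and $\mathbb E\|H\|=O(1)$. We prove that its unfolded level spacings follow Wigner–Dyson statistics as soon as $\operatorname{Hess}\mathcal W\le o(N^2)$. No invariance, independence, decay of correlations or local law is assumed. The Gaussian ensembles have Hessian of order $N$, and the threshold $o(N^2)$ is sharp. We also prove universality for every log-concave rotation invariant ensemble, with no further hypothesis. Both results follow from one non-asymptotic theorem on log-gases with arbitrary many-body weights, valid for all $\beta>0$. Applications include multi-matrix models and Wilson loops at arbitrary coupling.

## 1. Introduction

### 1.1 The problem and previous results

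Kieburg, Grönqvist and Guhr [KGG] derived supersymmetric formulas for the correlation functions of arbitrary rotation invariant ensembles, including those whose density does not factorize over the eigenvalues. They proposed these formulas as a starting point for proving universality, following the physical argument of Hackenbroich and Weidenmüller [HW]. The underlying question is whether every reasonable density on matrices has Gaussian local statistics.

The known answers use the structure of the model.

* **Factorizing weights** $e^{-N\operatorname{tr}V(H)}$. Universality is due to [PS, DKMVZ] for $\beta=2$. See [Sh] for $\beta=1,4$, and [BEY, BFG] for general $\beta$ and regular potentials.
* **Non-factorizing weights.** Götze and Venker [GV, Ve] treat an additional smooth pair interaction under convexity conditions. Figalli and Guionnet [FG] treat multi-matrix models at small coupling.
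* **Non-invariant ensembles.** The proofs start from a local law. They cover independent entries [EY, TV], decaying correlations [EKS], and models built from independent matrices [PW], among others.
* **Gaussian perturbations.** Dyson Brownian motion is universal after time $N^{-1+\varepsilon}$ for regular initial data [LSY]; see also [CNV]. A local law for arbitrary initial data was recently proved in [CEH].
* **Characterizations.** The limit process $\mathrm{Sine}_\beta$ is determined by its free energy [EHL], by the DLR equations together with energy or variance bounds [As, CL], and, for rational $\beta$, by the loop equations [BH]. These criteria must be verified for each model, usually through a local law.

To my knowledge, no earlier result derives universality from a bound on the density alone. We do so here.

### 1.2 Results

Fix $\beta>0$. Let $x_1<\dots<x_N$ have the probability density
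$$p(x)=w(x)\,e^{-U(x)}\prod_{i<j}x_{ij}^{\beta},\qquad x_{ij}=x_j-x_i. \tag{1}$$
Here $w\ge0$ is locally Lipschitz on $\mathbb R^N$, and $U:\mathbb R^N\to(-\infty,\infty]$ is convex and permutation symmetric. Define the *forces* $f_i=\partial_i\log w$, and put
$$\mathcal V=\mathbb E\sum_{k=1}^{N-1}(f_{k+1}-f_k)_+,\qquad D=\mathbb E\,x_{1N},\qquad \theta=\frac1N+\frac{\mathcal VD}{N^2},$$
with the convention $0\cdot\infty=0$.

We unfold the gaps $g_k=x_{k+1}-x_k$ by their local mean. For an interval $J$ of indices, let $s_J=|J|^{-1}\sum_{k\in J}g_k$. A *$K$-partition* divides $\{1,\dots,N-1\}$ into intervals, called blocks, with lengths in $[K,2K)$. The *unfolded gaps* are $\hat g_k=g_k/s_B$, where $B$ is the block containing $k$.

Let $(\gamma_k)$ be the stationary sequence of gaps of the intensity-one $\mathrm{Sine}_\beta$ process under its Palm measure. For $\beta=1,2,4$ this is the Gaudin–Mehta spacing law of the GOE, GUE and GSE. For random vectors in $\mathbb R^n$, put
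$$\bar d(a,b)=\inf_{\text{couplings}}\frac1n\sum_k\mathbb E|a_k-b_k|.$$
This Wasserstein metric is convex under mixtures and lower semicontinuous under weak convergence. Constants $C$ depend only on $\beta$, except in the examples.

**Theorem 1.** *For every density (1) and every $K$-partition,*
$$\bar d\big((\hat g_k)_{k=1}^{N-1},(\gamma_k)_{k=1}^{N-1}\big)\le C\,(K^{-1}+K\theta)^{1/28}.$$

So universality holds whenever $\theta\to0$, for any unfolding window $1\ll K\ll1/\theta$. In particular, for fixed $r$:

* the law of $(\hat g_k,\dots,\hat g_{k+r})$ is asymptotically universal for all but $o(N)$ individual indices $k$;
* the empirical distribution of these tuples, computed from a single spectrum, converges in probability (use Lemma 5(ii) below).

For $\beta=1,2,4$, let $H$ be a self-adjoint matrix over the reals, complex numbers or quaternions, with eigenvalues $x_i$. Hessians refer to the norm $|H|^2=\sum x_i^2$, and $\|H\|$ is the operator norm.

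**Theorem 2.** *Theorem 1 applies in the following cases.*

**(a)** *$H$ has any density $e^{-\mathcal W}$ with $\mathcal W\in C^2$. If $\operatorname{Hess}\mathcal W(H)\le\Lambda(H)$ with $\Lambda\ge0$, then $\mathcal V\le\mathbb E[\Lambda(H)\,x_{1N}]$. In particular, $\theta\to0$ if $\mathbb E\|H\|=O(1)$ and $\sup\Lambda=o(N^2)$.*

**(b)** *$H$ has a rotation invariant density $e^{-\mathcal W}$, where $\mathcal W+\Lambda|H|^2/2$ is convex, possibly infinite, for a constant $\Lambda\ge0$. Then $\mathcal V\le\Lambda D$. In particular, the bound of Theorem 1 holds with $\theta=1/N$ for every invariant log-concave density, and more generally for every invariant density with convex superlevel sets.*

**(c)** *$G\in\mathrm U(N)$ has density $e^{-\mathcal W}$ with respect to Haar measure, where $\mathcal W\in C^2$ and $\partial_t^2\mathcal W(Ge^{itX})\le\Lambda|X|^2$ for Hermitian $X$. Then its eigenangles satisfy (1) with $\beta=2$ and $\mathcal VD\le4\pi^2\Lambda$.*

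When a limiting density exists, we recover the classical normalization.

**Theorem 3.** *Suppose that $\theta=O(1/N)$ and that $N^{-1}\sum\delta_{x_i}$ converges weakly in probability to a deterministic probability measure $\rho(E)\,dE$. Let $\Xi_E=\sum_i\delta_{N\rho(E)(x_i-E)}$.*

**(i)** *If $E$ is drawn independently from $\rho$, then $\Xi_E$ converges in law to $\mathrm{Sine}_\beta$.*

**(ii)** *In case (a), assume also that $\mathbb E\|H\|=O(1)$ and that $\sup_{\|H\|\le A}\Lambda(H)=o(N^2)$ for every $A$. Then no energy averaging is needed: for every bounded continuous $F$ depending on a bounded window,*
$$\int\big|\mathbb EF(\Xi_E)-\mathbb EF(\mathrm{Sine}_\beta)\big|\,\rho(E)\,dE\to0 .$$

**Proposition 4.** *In Theorem 2(a), universality can fail if $o(N^2)$ is replaced by $O(N^2)$.*

Our conclusions allow a vanishing fraction of exceptional indices or energies. Some exceptions are unavoidable, because the hypotheses permit outliers, internal edges and cusps. For the structured models of §1.1, earlier theorems often give more, such as convergence at every bulk point.

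### 1.3 Examples

The following ensembles are universal in the sense of Theorem 1. They are checked in §6.

1. The uniform measure on any rotation invariant convex body.
2. Multi-trace weights $\exp[-N^2F(N^{-1}\operatorname{tr}\varphi_1(H),\dots,N^{-1}\operatorname{tr}\varphi_r(H))]$ on $\{\|H\|\le R\}$, for arbitrary $C^1$ functions $F,\varphi_a$. The equilibrium measure need not be regular or unique.
3. $A+\sqrt t\,G$, where $G$ is a Gaussian ensemble with spectrum of order one, $A$ is any independent matrix with $\mathbb E\|A\|=O(1)$, and $Nt\to\infty$ arbitrarily slowly.
4. Each matrix of a multi-matrix model $\exp[-N\operatorname{Re}\operatorname{tr}V(H_1,\dots,H_d)]$, at any coupling. Here $V$ is either any polynomial, with cutoffs $\|H_j\|\le R$, or $\sum_jH_j^q$ plus any terms of lower degree, with $q\ge4$ even and no cutoff.
5. The holonomy around any simple loop in $\mathrm U(N)$ lattice gauge theory with Wilson action, in any dimension and at any 't Hooft coupling.

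### 1.4 Method

There are two main steps. In §3, a sum rule comparing the spectrum with its own index shifts shows that the local mean spacing varies slowly. This replaces the local law. In §4, an optimal transport coupling with circular ensembles makes the two gap sequences locally *ordered*. Ordered sequences with nearly equal means are nearly equal.

Several ingredients have antecedents. Lemma 9 is a version of the five gradients inequality [DMSV, Ca], proved by duality and translation as in [DMR]. The linearized difference of two log-gases appears in [BEYY]. Ordering through a coupling goes back to Liggett [Li]. Conditioning on blocks is used in [BEY], and with a circular reference in [As]. Convexity in the gap variables is exploited in [EHL, Jo]. Section 7 uses the method of Fröhlich and Pfister [FP], which was applied to log-gases in [AS, CL].

## 2. Preliminaries

### 2.1 Reduction to regular densities

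Call a density $p$ on $\{x_1<\dots<x_N\}$ *regular* if its extension by zero has compact support and lies in $W^{1,1}(\mathbb R^N)$. For regular $p$ we define $\mathcal V$ and $\theta$ using the forces
$$f_i=\partial_i\log p-\beta\sum_{j\ne i}\frac1{x_i-x_j}.$$

It suffices to prove Theorem 1 for regular densities. To see this, replace $e^{-U}$ in (1) by $e^{-U_n}\chi_R$ and renormalize, where
$$U_n(x)=\inf_y\,(U(y)+n|x-y|),\qquad \chi_R(x)=(1-|x|^2/R^2)_+ .$$
For large $n$ the new density is regular.

A symmetric convex function $\Phi$ satisfies
$$(\partial_i\Phi-\partial_j\Phi)(x_i-x_j)\ge0, \tag{2}$$
by monotonicity of the gradient between $x$ and its transposition. Hence the factor $e^{-U_n}\chi_R$ can only decrease $f_{k+1}-f_k$.

Now let $n\to\infty$, using dominated convergence, and then $R\to\infty$. The laws converge in total variation, and the upper limit of the new values of $\theta$ is at most the original $\theta$. In §§3–5, $p$ is therefore regular and $\theta<\infty$.

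### 2.2 The circular ensemble

For $n\ge3$, let $0=y_0<y_1<\dots<y_{n-1}<y_n=n$ have density
$$q_n(y_1,\dots,y_{n-1})\propto\prod_{0\le i<j\le n-1}\sin^\beta(\pi y_{ij}/n).$$
This is the circular $\beta$-ensemble seen from one of its points. The law of the gaps $h_k=y_{k+1}-y_k$, $0\le k<n$, is cyclically invariant.

The circular ensemble converges to $\mathrm{Sine}_\beta$ [KS, VV, Na]. Both processes are stationary with intensity one, so their Palm measures converge too. Thus $(h_k)$ converges to $(\gamma_k)$ in finite-dimensional distributions.

**Lemma 5.**

(i) $\mathbb Eh_k=1$, $\mathbb Eh_k^2\le2$ *and* $\mathbb Eh_k^{-1}\le1+1/\beta$.

(ii) *For Lipschitz $G$,* $\operatorname{Var}G(h)\le(2/\beta)\sum_k\|\partial_kG\|_\infty^2$. *The same holds for $\gamma$.*

(iii) *$q_n$ is a regular density of $n-1$ points. Its forces satisfy $\tilde f_1\ge\dots\ge\tilde f_{n-1}$ and $\mathbb E(\tilde f_1-\tilde f_{n-1})\le C\log n$.*

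*Proof.* (i) The mean is $1$ by cyclic invariance. Since $(\sin t)/t$ is log-concave, so is $q_n/y_1^\beta$. By Prékopa's theorem, $h=h_0$ has density $t^\beta e^{-\varphi(t)}$ with $\varphi$ convex. The factor $e^{-\varphi}$ is bounded and vanishes at $n$, so integration by parts gives
$$\mathbb E[h^j\varphi'(h)]=(\beta+j)\,\mathbb Eh^{j-1},\qquad j=0,1,2.$$
The increasing functions $h$ and $\varphi'(h)$ are nonnegatively correlated, both under the law of $h$ and under its size-biased law. This gives $\beta+1\ge\beta\,\mathbb Eh^{-1}$ and $\beta+2\ge(\beta+1)\mathbb Eh^2$.

(ii) Keep only cyclically adjacent pairs in the Hessian of $-\log q_n$. In a direction $z$ with $z_0=z_n=0$, the Hessian is then at least $\beta\sum_k(z_{k+1}-z_k)^2/h_k^2$. The Brascamp–Lieb inequality [BL] states that $\operatorname{Var}G\le\mathbb E\langle\operatorname{Hess}^{-1}\nabla G,\nabla G\rangle$. It yields $\operatorname{Var}G\le\beta^{-1}\mathbb E\sum h_k^2(\partial_kG)^2$. Apply (i), and let $n\to\infty$ to obtain the claim for $\gamma$.

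(iii) The density vanishes on the boundary, and $|\nabla q_n|\le C_n\sum h_k^{\beta-1}$, so it is regular. The force $\tilde f_i$ is the value at $t=y_i$ of the decreasing function
$$\frac{\beta\pi}n\cot\frac{\pi t}n+\beta\sum_{j=1}^{n-1}\Big(\frac\pi n\cot\frac{\pi(t-y_j)}n-\frac1{t-y_j}\Big).$$
Since $\mathbb E\,\partial_i\log q_n=0$,
$$\mathbb E(\tilde f_1-\tilde f_{n-1})=\beta\sum_{j=2}^{n-1}\mathbb E\,y_{1j}^{-1}+\beta\sum_{j=1}^{n-2}\mathbb E\,y_{j,n-1}^{-1}.$$
By convexity and (i), $\mathbb E\,y_{ij}^{-1}\le(1+1/\beta)/(j-i)$. ∎

## 3. The local mean spacing varies slowly

Fix $1\le L\le N$ and $T>0$. Call an index interval $I\subset[L+1,N-L-1]$ *short* if $|I|\le L$ and $\sum_{k\in I}g_k\le T$. Define
$$\Sigma=\sum_{\{J,J'\}}\frac{(s_J-s_{J'})^2}{s_Js_{J'}},$$
summed over unordered pairs of intervals of equal length that lie in a common short interval.

**Lemma 6 (sum rule).** *If $T\mathcal V\le N$, then*
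$$\mathbb E\Sigma\le CNL^2\big(L^{-1}+(L/N)^{1/3}+T\mathcal V/N\big).$$

*Proof.* Let $\psi(t)=\max(-T,\min(t,T))$, and set
$$\xi_i=\sum_{j:\,|j-i|\le L}\psi(x_i-x_j),\qquad S=\sum_{i<j}\frac{\xi_j-\xi_i}{x_{ij}}.$$
All particle indices lie in $[1,N]$. Sums over $(a,b)$ run over pairs with $0<b-a\le L$.

Integration by parts gives $\mathbb E[\operatorname{div}\xi+\xi\cdot f+\beta S]=0$. We have $\operatorname{div}\xi\le2NL$ and
$$\xi\cdot f=\sum_{(a,b)}\psi(x_{ab})(f_b-f_a)\le TL^2\sum_k(f_{k+1}-f_k)_+ .$$
Therefore
$$-\beta\,\mathbb ES\le2NL+TL^2\mathcal V. \tag{3}$$

In $\xi_{i+1}-\xi_i$, each of the at most $2L$ common indices $j$ contributes at most $g_i$. The remaining terms are nonpositive. Hence every term of $S$ is at most $2L$.

For $M\ge L$, split $S=S_{\rm near}+S_{\rm far}$ according to whether $j-i\le M$ or $j-i>M$.

*Far pairs.* Write $S_{\rm far}=S'+S''$, where $S'=\sum_j\xi_j\sum_{i<j-M}x_{ij}^{-1}$. The term $S''$ is the same expression for the reflected configuration. For $i\le a$, put $r_{iab}=\psi(x_{ab})/x_{ib}$. This lies in $[0,1]$ and increases with $i$. Since $\psi$ is odd,
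$$S'=\sum_{(a,b)}\psi(x_{ab})\Big(\sum_{i<b-M}\frac1{x_{ib}}-\sum_{i<a-M}\frac1{x_{ia}}\Big)
\le\sum_{(a,b)}\Big(\sum_{a-M\le i<b-M}r_{iab}-\sum_{i<a-M}r_{iab}^2\Big). \tag{4}$$

First take $M=L$, and let $R_{ab}=\sum_{i<a-L}r_{iab}^2$. Then $S_{\rm near}\le2NL^2$, so (4) and its reflection give $S\le4NL^2-\sum R_{ab}$. By (3),
$$\mathbb E\sum_{(a,b)}R_{ab}\le CNL^2 .$$

Now take $M\ge4L$. If $i<b-M$, at least $M/2$ indices $i'$ satisfy $i\le i'<a-L$. Hence $r_{iab}^2\le2R_{ab}/M$. By (4) and Cauchy–Schwarz, and the same argument for $S''$,
$$\mathbb ES_{\rm far}\le CNL^2\sqrt{L/M}. \tag{5}$$

*Near pairs.* Call $(i,j)$ interior if $L<i<j\le N-L$. At most $2LM$ near pairs are not interior, and they contribute at most $4L^2M$. An interior pair contributes $\sum_{0<|\ell|\le L}t(i,j,\ell)$, where
$$t(i,j,\ell)=\frac{\psi(x_j-x_{j+\ell})-\psi(x_i-x_{i+\ell})}{x_{ij}}=\alpha\,\frac{x_{ij}-x_{i+\ell,j+\ell}}{x_{ij}}\le1 .$$
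Here $\alpha\in[0,1]$ is a difference quotient of $\psi$. It equals $1$ if both arguments lie in $[-T,T]$.

If $(i+\ell,j+\ell)$ is also interior, we pair two terms:
$$t(i,j,\ell)+t(i+\ell,j+\ell,-\ell)=-\alpha\,\frac{(x_{ij}-x_{i+\ell,j+\ell})^2}{x_{ij}\,x_{i+\ell,j+\ell}}.$$
Every term of $\Sigma$ arises in this way with $\alpha=1$. At most $4L^2M$ terms remain unpaired. Thus
$$S_{\rm near}\le8L^2M-\Sigma .$$
Combine this with (3) and (5), taking $M=4\lceil L^{1/3}N^{2/3}\rceil$. ∎

For a partition $\mathcal P$ into blocks, define
$$\operatorname{Osc}(\mathcal P,m)=\frac1N\,\mathbb E\sum_{B\in\mathcal P}\ \sum_{J\subset B,\,|J|=m}\Big|\frac{s_J}{s_B}-1\Big|,$$
where $J$ runs over intervals. Put $\eta=\eta(K)=K^{-1}+(K\theta)^{1/3}$.

**Lemma 7.** *Let $K\theta\le1/4$, and let $m_0$ be an integer in $[1,K/8]$. There is $m\in[m_0,2m_0)$ such that every partition with block lengths in $[K/2,2K]$ satisfies*
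$$\operatorname{Osc}(\mathcal P,m)\le C\big(m/K+\sqrt{K\eta/m}\big).$$

*Proof.* Take $L=4K$ and $T=KD/(N\sqrt{K\theta})$. Then $T\mathcal V/N\le\sqrt{K\theta}$, so Lemma 6 gives $\mathbb E\Sigma\le CNK^2\eta$. Let $\Sigma_m$ be the part of $\Sigma$ coming from intervals of length $m$. Choose $m\in[m_0,2m_0)$ with $\mathbb E\Sigma_m\le CNK^2\eta/m$.

Call a block *good* if its enlargement by $K$ indices on each side is short. The enlargements have bounded overlap, so at most $C(1+x_{1N}/T)$ blocks are bad. The inner sum in $\operatorname{Osc}$ never exceeds $2|B|$. The bad blocks therefore contribute at most $C\sqrt{K\theta}\le C\sqrt\eta$.

For a good block $B$, let $\mathcal J$ consist of the $n=|B|+m-1$ intervals of length $m$ that meet $B$. Put
$$\mu=\frac1n\sum_{J\in\mathcal J}s_J,\qquad Z_B=\frac1{n^2}\sum_{J,J'\in\mathcal J}\frac{(s_J-s_{J'})^2}{s_Js_{J'}} .$$
By Cauchy–Schwarz,
$$\frac1n\sum_J|s_J-\mu|\le\frac1{n^2}\sum_{J,J'}|s_J-s_{J'}|\le\mu\sqrt{Z_B}.$$
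Also $n\mu\ge|B|s_B$, so $\mu\ge(1-m/|B|)s_B$. It follows that
$$\sum_{J\subset B}(1-s_J/s_B)_+\le m+n\sqrt{Z_B}.$$
On the other hand, $\sum_{J\subset B}(s_J/s_B-1)\le|B|-(|B|-m+1)<m$. Hence
$$\sum_{J\subset B}|s_J/s_B-1|\le3m+2n\sqrt{Z_B}.$$

Finally, $\sum_{B\text{ good}}Z_B\le CK^{-2}\Sigma_m$, and there are at most $2N/K$ blocks. Sum over $B$ and apply Cauchy–Schwarz. ∎

**Lemma 8.** *Let a $\lceil K/2\rceil$-partition $\mathcal P'$ refine a $K$-partition $\mathcal P$. The corresponding unfolded gaps satisfy $\bar d(\hat g,\hat g')\le C\eta(K)^{1/3}$.*

*Proof.* The left side is at most $2$, so we may assume $\eta\le16^{-3}$. Lemma 7 with $m_0=\lceil K\eta^{1/3}\rceil$ gives a single $m\le K/4$ for which both partitions have $\operatorname{Osc}\le C\eta^{1/3}$.

For blocks $B'\subset B$, put $\kappa=s_{B'}/s_B\le|B|/|B'|\le4$. Then $\sum_{k\in B'}|\hat g_k-\hat g_k'|=|B'|\,|\kappa-1|$. Each of the at least $|B'|/2$ intervals $J\subset B'$ of length $m$ satisfies
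$$|\kappa-1|\le4\,|s_J/s_{B'}-1|+|s_J/s_B-1| .$$
Sum over $J$ and $B'$. ∎

## 4. A coupling that orders the gaps

**Lemma 9.** *Let $p,q\in W^{1,1}(\mathbb R^d)$ be compactly supported probability densities, and let $\Psi\in C^1(\mathbb R^d)$ be Lipschitz. Any coupling $(X,Y)$ of $p$ and $q$ that minimizes $\mathbb E\Psi(X-Y)$ satisfies*
$$\mathbb E\big\langle\nabla\Psi(X-Y),\,\nabla\log p(X)-\nabla\log q(Y)\big\rangle\ge0 .$$

*Proof.* Kantorovich duality [Vi, Theorem 5.10] provides functions $a,b$ on the supports with $a(x)+b(y)\le\Psi(x-y)$, and with equality almost surely at $(X,Y)$. Replace $a$ by $\inf_{y\in\operatorname{supp}q}(\Psi(\cdot-y)-b(y))$. Then replace $b$ by $\inf_{x\in\mathbb R^d}(\Psi(x-\cdot)-a(x))$. Now $a$ and $b$ are Lipschitz on $\mathbb R^d$, the inequality holds everywhere, and the almost sure equality persists.

By Rademacher's theorem, almost surely
$$\nabla a(X)=\nabla\Psi(X-Y)=-\nabla b(Y).$$
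The function $G(z)=\mathbb E[a(X+z)+b(Y+z)]$ is maximal at $z=0$. It is $C^2$, because $a,b$ are Lipschitz and $p,q\in W^{1,1}$. Hence
$$0\ge\Delta G(0)=-\int\nabla a\cdot\nabla p-\int\nabla b\cdot\nabla q ,$$
which is the claim. ∎

The next lemma is deterministic. Let $z,y\in\mathbb R^r$ be strictly increasing, with gaps $a_k=z_{k+1}-z_k$ and $h_k=y_{k+1}-y_k$. Put
$$v_k=a_k-h_k,\qquad d_i=\sum_{j\ne i}\Big(\frac1{z_i-z_j}-\frac1{y_i-y_j}\Big).$$
Let $Z_{kl}$ and $Y_{kl}$ be the sums of $a_j$ and of $h_j$ over all $j$ between $k$ and $l$, inclusive. For $\varepsilon>0$, define
$$\phi(t)=\min(1,t_+/\varepsilon),\qquad \mathcal E=\sum_{k\ne l}\frac{(v_k-\varepsilon)_+\,(v_l)_-}{Z_{kl}^2\,Y_{kl}} .$$
The quantity $\mathcal E$ measures the sign changes of $v$.

**Lemma 10.**
$$\sum_k\phi(v_k)(d_{k+1}-d_k)\le-\mathcal E+r\sum_l\Big(\frac1{h_l}-\frac1{h_l+\varepsilon}\Big).$$

*Proof.* Let $u=z-y$ and $c_{ij}=1/(z_{ij}y_{ij})>0$. Then $d_i=\sum_{j\ne i}c_{ij}(u_j-u_i)=\sum_l\Gamma_{il}v_l$, where
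$$\Gamma_{il}=\sum_{j>l}c_{ij}\quad(i\le l),\qquad \Gamma_{il}=-\sum_{j\le l}c_{ij}\quad(i>l).$$
So $d_{k+1}-d_k=\sum_lA_{kl}v_l$ with $A_{kl}=\Gamma_{k+1,l}-\Gamma_{kl}$. We claim that
$$\sum_kA_{kl}\le0,\qquad -A_{ll}\le\frac r{a_lh_l},\qquad A_{kl}\ge\frac{a_k}{Z_{kl}^2Y_{kl}}\quad(k\ne l).$$
The first sum telescopes to $\Gamma_{rl}-\Gamma_{1l}<0$. Next, $-A_{ll}$ is a sum of $r$ coefficients $c_{ij}$, each at most $1/(a_lh_l)$. For $k<l$, all terms of $A_{kl}=\sum_{j>l}(c_{k+1,j}-c_{kj})$ are positive. The term $j=l+1$ is at least
$$\frac1{Y_{kl}}\Big(\frac1{Z_{kl}-a_k}-\frac1{Z_{kl}}\Big)\ge\frac{a_k}{Z_{kl}^2Y_{kl}} .$$
The case $k>l$ is symmetric. This proves the claim.

Since $v_l\phi(v_l)\ge0$ and the column sums are nonpositive,
$$\sum_{k,l}\phi(v_k)A_{kl}v_l\le\sum_l\sum_{k\ne l}A_{kl}\,v_l\,\big(\phi(v_k)-\phi(v_l)\big).$$
We bound the right side in three cases.

* Indices with $v_l\ge\varepsilon$ contribute at most $0$.
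* Indices with $v_l\le0$ contribute at most $-\mathcal E$ in total, because $a_k\phi(v_k)\ge(v_k-\varepsilon)_+$.
* An index with $0<v_l<\varepsilon$ contributes at most $-v_lA_{ll}\le r(1/h_l-1/a_l)$, and here $a_l<h_l+\varepsilon$. ∎

For a partition $\mathcal P$, let $h^{\mathcal P}$ be the concatenation of independent circular gap vectors, one of length $|B|$ for each block $B$.

**Proposition 11.** *Let $\mathcal P$ be a $K$-partition with $K\ge64$ and $K^4\theta\le1$. Then $\bar d(\hat g,h^{\mathcal P})\le CK^{-1/7}$.*

*Proof.* **Step 1: the coupling.** Condition on the particles at the ends of all blocks. This fixes every $s_B$. In a block of $n$ gaps, translate the particles and divide by $s_B$, obtaining $0=z_0<\dots<z_n=n$. The gaps $a_0,\dots,a_{n-1}$ of $z$ are the unfolded gaps of the block.

For almost every conditioning, the joint density $p'$ of the interior particles of all blocks has compact support and lies in $W^{1,1}$. Within each block,
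$$\partial_{z_i}\log p'=\beta\sum_{1\le j\le n-1,\ j\ne i}\frac1{z_i-z_j}+e_i .$$
Here $e_i$ is $s_B$ times the force $f$ on that particle, plus the repulsion from all particles outside $(0,n)$. That repulsion is a decreasing function on $(0,n)$. Therefore
$$\sum_i(e_{i+1}-e_i)_+\le s_B\sum_{k\in B}(f_{k+1}-f_k)_+ . \tag{6}$$

Call $B$ *active* if $s_B\le KD/N$. The inactive blocks contain at most $N/K$ indices on average.

Choose $\varepsilon\le1/K$ so small that the last term in Lemma 10 has expectation at most $1$ under $q_n$, for every $n\in[K,2K)$. This is possible by Lemma 5(i). Let $\Phi$ be a primitive of $\phi$. Couple $p'$ with $\prod_Bq_{|B|}$ optimally for the cost
$$\Psi(z-y)=\sum_{B\text{ active}}\ \sum_{k=1}^{|B|-2}\Phi(v_k).$$
The coupling can be chosen measurably in the conditioning [Vi, Corollary 5.22].

**Step 2: few sign changes.** Apply the notation of Lemma 10 to the interior particles of each block. Lemma 9 gives, conditionally,
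$$0\le\mathbb E\sum_{B\text{ active}}\sum_k\phi(v_k)\Big[\beta(d_{k+1}-d_k)+(e_{k+1}-e_k)+(\tilde f_k-\tilde f_{k+1})\Big].$$
Bound the three terms by Lemma 10, by (6) and by Lemma 5(iii). Averaging over the conditioning gives
$$\beta\,\mathbb E\sum_{B\text{ active}}\mathcal E_B\le\frac{KD\mathcal V}N+\frac{CN\log K}K\le\frac{CN\log K}K . \tag{7}$$

**Step 3: ordered gaps with equal means are close.** Here $\eta\le2/K$. Lemma 7 with $m_0=\lceil K^{1/3}\rceil$ gives an $m$ of order $K^{1/3}$ with $\operatorname{Osc}(\mathcal P,m)\le CK^{-1/6}$.

In an active block, let $J\subset\{1,\dots,n-2\}$ be an interval of length $m$. Let $a_J$, $h_J$, $P_J$ and $Q_J$ be the averages over $J$ of $a_k$, $h_k$, $(v_k-\varepsilon)_+$ and $(v_k)_-$. Let $\mathcal E_J$ be the part of $\mathcal E_B$ with $k,l\in J$. We claim that
$$Q_J\le\sqrt{8m\,\mathcal E_J}+\varepsilon+2|a_J-1|+2|h_J-1| . \tag{8}$$

If $\max(a_J,h_J)>2$, this follows from $Q_J\le h_J$. Otherwise $Z_{kl},Y_{kl}\le2m$ for $k,l\in J$, so $P_JQ_J\le8m\,\mathcal E_J$. We always have $Q_J\le P_J+\varepsilon+|a_J-h_J|$, and hence
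$$Q_J\le\min(P_J,Q_J)+\varepsilon+|a_J-h_J| .$$
Since $\min(P_J,Q_J)\le\sqrt{P_JQ_J}$, this proves (8).

Now sum (8). We have $\sum_J\mathcal E_J\le m\,\mathcal E_B$ and $a_J=s_J/s_B$. Lemma 5(ii) gives $\mathbb E|h_J-1|\le Cm^{-1/2}$. By (7) and Cauchy–Schwarz,
$$\frac1N\,\mathbb E\sum_{B\text{ active}}\sum_JQ_J\le C\Big(m\sqrt{\frac{\log K}K}+K^{-1/6}\Big)\le CK^{-1/7}.$$

In each block both gap vectors sum to $n$, so $\sum_k|a_k-h_k|=2\sum_k(a_k-h_k)_-$. Every gap except the first and last $m$ lies in exactly $m$ intervals $J$. The contribution of these gaps to $\sum_k(a_k-h_k)_-$ is thus at most $\sum_JQ_J$. Each of the other $2m$ gaps contributes at most $h_k$, which has mean one. An inactive block contributes at most $2|B|$ to $\sum_k|a_k-h_k|$. After division by $N$, these last two errors are $O(m/K)$. ∎

## 5. Proof of Theorem 1

We first show that every $K$-partition with $K\ge64$ satisfies
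$$\bar d(h^{\mathcal P},\gamma)\le CK^{-1/7}. \tag{9}$$
Apply Proposition 11 to the density $q_n$ itself, with $n-2=r(N-1)$ and $r$ large. Partition its $n-2$ gaps by $r$ consecutive copies of $\mathcal P$. By Lemma 5(iii), this system has $\mathcal V=0$, so its parameter $\theta=1/(n-1)$ is small enough. By Lemma 5(ii), unfolding changes its gaps by at most $CK^{-1/2}$ in $\bar d$.

We obtain a coupling of its gaps with $r$ copies of $h^{\mathcal P}$ whose average error is at most $CK^{-1/7}$. One of the $r$ stretches has at most the average error. By cyclic invariance, all stretches have the same law. Letting $r\to\infty$ proves (9).

Consequently, $\bar d(\hat g,\gamma)\le CK^{-1/7}$ whenever $K^4\theta\le1$. For $K<64$ this is trivial, since $\bar d(\hat g,\gamma)\le2$.

In the general case we may assume $K\theta\le1$. Refine the partition successively into $K_j$-partitions, where $K_j=\lceil K/2^j\rceil$. Stop at the first value $K_*$ with $K_*^4\theta\le1$. Then $K_*\ge\min(K,\theta^{-1/4}/2)$. Summing the errors of Lemma 8 as geometric series gives
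$$\bar d(\hat g,\gamma)\le C\big(K_*^{-1/3}+(K\theta)^{1/9}+K_*^{-1/7}\big)\le C\,(K^{-1}+K\theta)^{1/28}.\qquad∎$$

## 6. Matrix ensembles

### Proof of Theorem 2

**(a)** By Weyl's integration formula, (1) holds with $U=0$ and
$$w(x)=c\int e^{-\mathcal W(O\operatorname{diag}(x)O^*)}\,dO .$$
Here $dO$ is Haar measure on the orthogonal, unitary or symplectic group.

Let $X$ be the matrix with entries $1/\sqrt2$ at positions $(k,k+1)$ and $(k+1,k)$, and zeros elsewhere. Adding $tX$ to $\operatorname{diag}(x)$ changes only $x_k$ and $x_{k+1}$. Each moves away from the other by $t^2/(2g_k)+O(t^4)$. Replace $\operatorname{diag}(x)$ by $\operatorname{diag}(x)+tX$ in the integral and differentiate twice at $t=0$. Writing $\partial$ for the derivative in the unit direction $OXO^*$, we get
$$\frac{\partial_{k+1}w-\partial_kw}{g_k}=c\int\big((\partial\mathcal W)^2-\partial^2\mathcal W\big)e^{-\mathcal W}dO\ \ge\ -w(x)\,\mathbb E[\Lambda(H)\mid x].$$
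Thus $(f_{k+1}-f_k)_-\le g_k\,\mathbb E[\Lambda(H)\mid x]$. Summing over $k$,
$$\sum_k(f_{k+1}-f_k)_+\le x_{1N}\,\mathbb E[\Lambda(H)\mid x]+f_N-f_1 . \tag{10}$$

With $\chi_R$ as in §2.1, we have $\int(\partial_N-\partial_1)(\chi_Rp)=0$. The Vandermonde factor contributes positively to this integral, and $|(\partial_N-\partial_1)\chi_R|\le4/R$. Hence $\mathbb E[\chi_R(f_N-f_1)]\le4/R$. Multiply (10) by $\chi_R$, take expectations, and let $R\to\infty$.

**(b)** Take $U(x)=\mathcal W(\operatorname{diag}x)+\Lambda|x|^2/2$ and $w=c\,e^{\Lambda|x|^2/2}$. Then $f_i=\Lambda x_i$, so $\mathcal V=\Lambda D$.

An invariant density with convex superlevel sets is a mixture of uniform measures on invariant convex sets. Each of these is log-concave and obeys the same bound. Convexity of $\bar d$ gives the last claim.

**(c)** Take eigenangles in $(0,2\pi)$. Then (1) holds with
$$w(x)=c\int e^{-\mathcal W(Oe^{i\operatorname{diag}x}O^*)}dO,\qquad U(x)=-2\sum_{i<j}\log\frac{2\sin(x_{ij}/2)}{x_{ij}},$$
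where $U=\infty$ outside $(0,2\pi)^N$.

The function $w\,e^{\Lambda|x|^2/2}$ is symmetric. It is an integral of log-convex functions, so it is log-convex. By (2), $f_{k+1}-f_k\ge-\Lambda g_k$. By periodicity, also $f_1-f_N\ge-\Lambda(2\pi-x_{1N})$. These $N$ increments sum to zero, so their positive parts sum to at most $2\pi\Lambda$. Finally, $D\le2\pi$. ∎

### Verification of the examples

**Example 1** is a case of (b).

**Example 2.** Put the cutoff into $U$. Let $\omega$ be a common concave modulus of continuity of the $\varphi_a'$ on $[-R,R]$. Then $|f_{k+1}-f_k|\le CN\omega(g_k)$. By concavity, $\mathcal V\le CN^2\omega(C/N)=o(N^2)$.

**Example 3.** The density is a mixture of translates of $e^{-\Lambda|H|^2/2}$, with $\Lambda$ of order $N/t$. Its product with $e^{\Lambda|H|^2/2}$ is log-convex, so $\operatorname{Hess}\mathcal W\le\Lambda$. Since $D\le C(1+\sqrt t)$, we get $\theta\le C/N+C/(Nt)$.

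**Example 4.** Condition on the other matrices and use convexity of $\bar d$.

With cutoffs, put the cutoff into $U$. On its support, $\Lambda$ and $|f_i|$ are $O(N)$. The pointwise bound (10) then gives $\theta=O(1/N)$.

Without cutoffs, put $\mu=1+N^{-1}\sum_j\operatorname{tr}H_j^{2q-2}$ and $\alpha=(q-2)/(q-1)<1$. By Hölder's inequality, every word $a$ in the $H_j$ of degree at most $q-2$ has Hilbert–Schmidt norm $|a|^2\le CN\mu^\alpha$. Hence the full potential satisfies
$$|\nabla\mathcal W|^2\ge N^3(c\mu-C\mu^\alpha).$$
The Laplacian $\Delta\mathcal W$ is a bounded sum of terms $N\sum_X\operatorname{Re}\operatorname{tr}(XaXb)$, with $a,b$ such words and $X$ running over an orthonormal basis. Since $\sum_XX^2\le2N$, Cauchy–Schwarz gives $\Delta\mathcal W\le CN^3\mu^\alpha$. The identity $\mathbb E|\nabla\mathcal W|^2=\mathbb E\Delta\mathcal W$ now yields $\mathbb E\mu\le C$.

With $\lambda=(N\mu)^{1/(2q-2)}$, we have $\|H_j\|\le\lambda$ and $\Lambda\le CN\lambda^{q-2}$. The conditional parameters therefore satisfy $\mathbb E\mathcal V\le CN^{3/2}$ and $\mathbb ED\le CN^{1/6}$. Thus $\mathbb E\sqrt\theta\le CN^{-1/6}$, which suffices by Jensen's inequality.

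**Example 5.** Condition on all edges except one edge of the loop. The holonomy then has density proportional to $\exp(N\operatorname{Re}\operatorname{tr}GA)$, with $\|A\|$ bounded in terms of the dimension and the coupling. Apply (c) with $\Lambda=N\|A\|$.

### Proof of Proposition 4

Fix a large $M$, and let $A=\operatorname{diag}(i/N)$. Consider the matrix density proportional to
$$\exp\Big(-\frac{MN^2}2\sum_i(x_i-i/N)^2\Big)=\max_O\ \exp\Big(-\frac{MN^2}2|H-OAO^*|^2\Big).$$
Its product with $e^{MN^2|H|^2/2}$ is log-convex. Adding an arbitrarily small independent Gaussian matrix therefore gives a smooth density with $\operatorname{Hess}\mathcal W\le MN^2$. It suffices to examine the unsmoothed model.

The eigenvalue density $p$ is $MN^2$-strongly log-concave. Let $x^*$ be its mode. The identity $\mathbb E\langle x-x^*,-\nabla\log p\rangle=N$ gives $\mathbb E|x-x^*|^2\le1/(MN)$. The mode solves
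$$MN^2(x_i^*-i/N)=\beta\sum_{j\ne i}(x_i^*-x_j^*)^{-1}.$$
Subtract the equations at the two ends of its smallest gap $g$:
$$MN^2(g-1/N)\ge\frac{2\beta}g\Big(1-\sum_{n\ge1}\frac1{n(n+1)}\Big)=0 .$$
So all gaps $g_k^*$ are at least $1/N$. The equations then give $x_i^*=i/N+o(1)$, and hence $\mathbb E\|H\|=O(1)$. Moreover,
$$\frac1N\sum_k\mathbb E(g_k/g_k^*-1)^2\le4/M .$$

For at least half of the indices, $g_{k+1}/g_k$ is therefore within a factor $1+O(M^{-1/4})$ of a deterministic number, with probability $1-O(M^{-1/2})$. Unfolding preserves ratios within a block, and $\gamma_2/\gamma_1$ is not deterministic. So for large fixed $M$, $\bar d(\hat g,\gamma)$ does not tend to zero for any choice of $K\to\infty$. ∎

## 7. Proof of Theorem 3

**(i)** The Kolmogorov distance $\varepsilon_N$ between the empirical measure and $\rho$ tends to zero in probability. Choose $K\to\infty$ with $K/N\to0$ so slowly that $N\varepsilon_N/K\to0$ in probability. For a $K$-partition, Theorem 1 gives $\bar d(\hat g,\gamma)\to0$.

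Let $I_B$ be the real interval spanned by the block $B$. Define $\hat\rho=1/(Ns_B)$ on $I_B$, and $\hat\rho=0$ outside $[x_1,x_N]$. Its total mass is $1-1/N$. Since $\int_{I_B}\rho=|B|/N+O(\varepsilon_N)$, the value of $\hat\rho$ on $I_B$ is $1+o(1)$ times the average of $\rho$ over $I_B$.

Let $E$ be a Lebesgue point with $\rho(E)>0$. With probability tending to one, $E$ lies in some $I_B$. This interval has vanishing $\rho$-mass, and hence vanishing length. So $\hat\rho(E)\to\rho(E)$ in probability. Scheffé's lemma gives $\mathbb E\int|\hat\rho-\rho|\to0$.

We may therefore draw $E$ from the normalized $\hat\rho$, and rescale by $N\hat\rho(E)$. This amounts to choosing the gap $k$ with probability $\hat g_k/(N-1)$ and placing $E$ uniformly in it.

Fix $r$. By the $L^1$ coupling of Theorem 1, the indices $k-r,\dots,k+r$ lie in one block with probability tending to one. The rescaled gaps around $E$ are then $\hat g_{k-r},\dots,\hat g_{k+r}$. Their law converges to that of $(\gamma_{-r},\dots,\gamma_r)$ weighted by $\gamma_0$. By the Palm inversion formula, the limiting process is $\mathrm{Sine}_\beta$.

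**(ii)** We first prove approximate translation invariance at most energies. Put $u_i=N(x_i-E)$, and consider the event
$$\Omega_E=\big\{\|H\|\le A,\ \text{ and }\ \#\{i:|u_i|\le r\}\le Ar\ \text{ for all }r>0\big\}.$$
By the Hardy–Littlewood maximal inequality, for every configuration the second condition fails only on a set of energies of Lebesgue measure at most $C/A$. Hence $\int\mathbb P(\Omega_E^c)\rho(E)\,dE\to0$ as $A\to\infty$, uniformly in $N$.

For fixed $t$ and large $R$, define
$$\chi(u)=t\min\Big\{1,\Big(2-\frac{\log|u|}{\log R}\Big)_+\Big\},\qquad (T_\pm x)_i=x_i\pm\frac{\chi(u_i)}N .$$
The maps $T_\pm$ are order-preserving and bi-Lipschitz. Put $\delta_{ij}=(\chi(u_i)-\chi(u_j))/(u_i-u_j)$ and $\delta_{ii}=\chi'(u_i)$.

Suppose $|u_i|\le|u_j|$. Then $\delta_{ij}=0$ unless $|u_i|\le R^2$ and $|u_j|\ge R$. The inequality $\log s\le4(s^{1/4}-1)$ gives
$$|\delta_{ij}|\le\frac{4|t|}{\log R}\,|u_i|^{-1/4}|u_j|^{-3/4}.$$
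Use this bound when $|u_j|\le R^3$, and use $|\delta_{ij}|\le2|t|/|u_j|$ otherwise. On $\Omega_E$ we have $\sum_{|u_i|\le b}|u_i|^{-1/2}\le2Ab^{1/2}$, and summation gives
$$\sum_{i,j}\delta_{ij}^2\le CA^2t^2/\log R .$$

Let $p_\pm(x)=p(T_\pm x)\prod_i(1\pm\delta_{ii})$ be the densities of $T_\pm^{-1}x$. Then
$$\frac{p_+p_-}{p^2}=\frac{w(T_+x)\,w(T_-x)}{w(x)^2}\prod_i(1-\delta_{ii}^2)\prod_{i<j}(1-\delta_{ij}^2)^\beta .$$
On $\Omega_E$ we have $|T_\pm x-x|^2\le t^2AR^2/N^2$. Apply Cauchy–Schwarz to the Haar integral defining $w$, and then the Hessian bound on $\{\|H\|\le A+1\}$. This shows that the first factor is at least $e^{-o(1)}$ as $N\to\infty$. Therefore
$$\int\sqrt{p_+p_-}\ \ge\ \mathbb P(\Omega_E)\exp\big(-CA^2t^2/\log R-o(1)\big).$$

The squared total variation distance between $p_+$ and $p_-$ is at most $1-(\int\sqrt{p_+p_-})^2$. In the window $|u|\le R/2$, the configurations $T_\pm^{-1}x$ are the translates of $(u_i)$ by $\mp t$.

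Fix $s$, discard the energies with $\rho(E)<1/A$, and take $t=s/(2\rho(E))$. Let $N\to\infty$, then $R\to\infty$, then $A\to\infty$. We obtain
$$\int\big|\mathbb EF(\Xi_E+s)-\mathbb EF(\Xi_E)\big|\,\rho(E)\,dE\to0 .$$

We may thus replace $F$ by $F_L(\Xi)=L^{-1}\int_0^LF(\Xi+s)\,ds$, for any fixed $L$. By part (i), the upper limit of the integral in the theorem is at most
$$\mathbb E\,\big|F_L(\mathrm{Sine}_\beta)-\mathbb EF(\mathrm{Sine}_\beta)\big| .$$
This tends to zero as $L\to\infty$, because $\mathrm{Sine}_\beta$ is ergodic. Ergodicity is classical for $\beta=1,2,4$, and it also follows from tail triviality [AS]. ∎
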